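\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\RR{\mathcal{R}}
\def\p{\partial}
\def\jj{\mathsf{j}}
\def\X{\mathsf{X}}
\def\D{\mathsf{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Radiative decay of the KdV soliton]{Radiative decay of the KdV soliton under the Kawahara flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B25, 35B40}
\keywords{KdV equation, Kawahara equation, soliton, radiation beyond all orders}

\begin{abstract}
For every small $\varepsilon>0$ we construct a global solution of the Kawahara equation
$$u_t+u_{3x}+\varepsilon u_{5x}+uu_x=0$$
that starts within $O(\varepsilon)$ of the KdV soliton, keeps the shape of a soliton for all positive times, and loses its whole amplitude by emitting exponentially small radiation. We prove the decay law predicted by formal exponential asymptotics, including its constant. The soliton is unchanged up to the time $\exp((2\pi+o(1))/\sqrt\varepsilon)$, and afterwards its amplitude decays like $12\pi^2/(\varepsilon\log^2t)$.
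\end{abstract}

\maketitle

\section{Introduction and main results}
\subsection{Introduction}
This paper concerns the behavior over very long times of the KdV soliton in the Kawahara equation
$$
(K_\varepsilon)\hspace*{2cm} u_t+u_{3x}+\varepsilon u_{5x}+uu_x=0,\qquad (t,x)\in\R^2,\quad 0<\varepsilon\ll1 .
$$
For $\varepsilon=0$ this is the KdV equation, with solitons $Q_c(x-ct)$, where
$$Q_c(x)=c\,Q(\sqrt c\,x),\qquad Q(x)=3\,\mathrm{sech}^2(x/2).$$
Molinet and Wang \cite{MW} proved that, for data in $H^s(\R)$ with $s\ge1$, the solutions of $(K_\varepsilon)$ converge to those of KdV on bounded time intervals. We ask how long a soliton survives, and what becomes of it afterwards.

Since the two dispersive terms compete, the phase velocity $\varepsilon\xi^4-\xi^2$ takes every positive value. A soliton of speed $c$ is therefore in resonance with linear waves of frequency close to $\varepsilon^{-1/2}$. It should emit them with an amplitude of order $e^{-\pi/\sqrt{\varepsilon c}}$, up to powers of $\varepsilon$. This amplitude was computed formally by Pomeau, Ramani and Grammaticos \cite{PRG} and by Grimshaw and Joshi \cite{GJ}. Benilov, Grimshaw and Kuznetsova \cite{BGK} argued, formally and numerically, that the radiation is one-sided and makes the soliton decay slowly. This is a standard example of decay beyond all orders \cite{Boyd}, together with the logarithmic decay of small $\phi^4$ breathers predicted by Segur and Kruskal \cite{SK}.

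The rigorous theory deals with the steady problem: there are travelling waves with exponentially small periodic tails, which have infinite mass (see \cite{HS,AT,Sun,Lom} and recently \cite{Fav}). For the evolution problem, Wright \cite{Wr} solved a simplified model, and Lustri, Chapman and Nicotra \cite{LCN} described the emergence of the oscillations at small times by asymptotic methods. Rigorous results on radiation damping such as \cite{SW} rely on a coupling that appears at a finite order of perturbation theory, whereas here it vanishes to all orders. To our knowledge the decay has not been proved for any solution of $(K_\varepsilon)$.

There are three difficulties. The time scale is exponentially long. The energy is indefinite, so it does not control perturbations. Finally, the emitted wave ends up carrying all the mass of the soliton, and it does not evolve linearly.

Our main idea is to trade precision in the stability analysis for precision in the approximate solution. Take $\varepsilon=1$ by scaling. We show that at time $t$ perturbations of the soliton grow at a rate at most about $t^{-\nu}$, for some small $\nu>0$. This allows a total growth of order $\exp(t^{1-\nu})$. We then construct an approximate solution with error $\exp(-t^{1-a})$, for $a>0$ as small as we wish, and solve backward from $t=\infty$ as in \cite{Me,Ma}.

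The approximate solution is built separately close to the soliton, where the decay law is determined, and far from it, where the wave needs a nonlinear phase correction as in long range scattering \cite{Oz}. In both regions we use a contraction argument in an algebra of truncated series, modelled on the formal norms for analytic symbols of \cite{BK,Sj}. It is known that conservation of $\int u$ forces a slowly varying soliton to come with a long flat shelf \cite{KN}. We put the shelf ahead of the soliton, which absorbs it, so that nothing is left behind.

\subsection{Main results}
\begin{theorem}\label{theo1}
Let $m\ge10$ be an integer. For small $\varepsilon>0$ there exist a real solution $u_\varepsilon\in C([0,\infty[;H^m(\R))$ of $(K_\varepsilon)$ with $\|u_\varepsilon(0)-Q\|_{H^m}\lesssim\varepsilon$, and a function $y_\varepsilon(t)$, with the following properties.
\begin{enumerate}
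\item If $t_\varepsilon\ge0$ and $\sqrt\varepsilon\log(1+t_\varepsilon)\to L\in[0,\infty]$ as $\varepsilon\to0$, then
$$u_\varepsilon(t_\varepsilon,\cdot+y_\varepsilon(t_\varepsilon))\to Q_c\ \mbox{ in }L^\infty(\R),\qquad c=\min(1,4\pi^2/L^2).$$
\item For each fixed $\varepsilon$,
$$\|u_\varepsilon(t)\|_{L^\infty}\sim\frac{12\pi^2}{\varepsilon\log^2t}\qquad\mbox{as }t\to\infty .$$
\end{enumerate}
\end{theorem}

For these solutions the KdV approximation thus holds, modulo translations, up to the time $e^{L/\sqrt\varepsilon}$ if $L\le2\pi$, and it fails if $L>2\pi$.

Theorem \ref{theo1} follows from the exact decay law. To state it, let $g$ be the continuous solution on $[0,1[$ of
\begin{equation}\label{borel}
\xi^2(1-\xi^2)g(\xi)=6\int_0^\xi g(\xi-\xi')g(\xi')\,d\xi',\qquad g(\xi)=\xi+O(\xi^3)\ \mbox{ as }\xi\to0,
\end{equation}
and set $K_*=12\int_0^1g(\xi)g(1-\xi)\,d\xi$. We show in the appendix that $g$ exists and is unique, and that $0<K_*<\infty$. This is the Stokes constant of \cite{PRG,GJ}. Its numerical value, about $19.97$, is not used below.

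\begin{theorem}\label{theo2}
Let $m\ge10$ be an integer. For small $\varepsilon>0$ there exist a real solution $u_\varepsilon\in C([0,\infty[;H^m(\R))$ of $(K_\varepsilon)$ and a positive decreasing function $c_\varepsilon$ with $c_\varepsilon(0)=1$ such that, with $y_\varepsilon(t)=\int_0^tc_\varepsilon$,
\begin{equation}\label{shape}
\|u_\varepsilon(0)-Q\|_{H^m}\le C\varepsilon,\qquad
\|u_\varepsilon(t)-Q_{c_\varepsilon(t)}(\cdot-y_\varepsilon(t))\|_{L^\infty}\le C\varepsilon\,c_\varepsilon(t)^2
\end{equation}
for all $t\ge0$, and
\begin{equation}\label{law}
\dot c_\varepsilon=-(1+o(1))\,\frac{4\pi^2K_*^2}{\varepsilon^3\sqrt{c_\varepsilon}}\,\exp\Bigl(-\frac{2\pi}{\sqrt{\varepsilon c_\varepsilon}}\Bigr).
\end{equation}
Here $C$ depends only on $m$, and $o(1)$ is a function of $\varepsilon c_\varepsilon(t)$ that tends to $0$ with its argument.
\end{theorem}

The initial data are produced by the construction. They are exponentially close in $H^m$ to the even localized profile of Proposition \ref{pro1}. We make no claim about the solution with datum exactly $Q$, or about arbitrary perturbations of it.

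\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$, $a\asymp b$ for $a\lesssim b\lesssim a$, and $a\sim b$ for $a/b\to1$. We set $\langle x\rangle=1+|x|$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $D=-i\p$ and $\p^{-1}f(x)=\int_{-\infty}^xf$. The $L^2$ scalar product is $(\cdot,\cdot)$.

Until the final rescaling we take $\varepsilon=1$ and the speed $c$ is small. We set
$$\K(u)=u_t+u_{3x}+u_{5x}+uu_x .$$
The resonant frequency $k$, its group velocity $V$, and the parameters $\delta,\tau$ are the functions of $c$ given by
$$
k^4-k^2=c,\quad k(0)=1,\qquad V=5k^4-3k^2,\qquad\delta=\sqrt c/k^2,\qquad\tau=e^{2\pi/\sqrt c}.
$$
Thus $V=2+7c+O(c^2)$ and $e^{-\pi/\delta}\sim\tau^{-1/2}$. Their values at $c_0$ are written $\delta_0,\tau_0$. Also
$$
L_0=k^4\p^4+k^2\p^2-c=k^4(\p^2+1)(\p^2-\delta^2),\qquad \Lambda_0(x)=Q(x)+\tfrac12xQ'(x),
$$
and we note that $\int\Lambda_0Q=18$.

We fix $m_0=m+10$, $\nu=10^{-3}$ and $0<\kappa\ll\eta\ll\gamma\ll\nu$. Constants may depend on these numbers, except for the constants $C$ in exponents such as $C\kappa$ or $C\eta$. All cutoffs are of Gevrey class $1+\kappa/2$. The cutoff $\chi$ vanishes on $]-\infty,1/2]$ and equals $1$ on $[1,\infty[$, and $\psi(x)=1-\chi(|x|)$.

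\subsection{Function spaces}\label{spaces}
Let $\Omega$ be a planar region with coordinate derivatives $\p_1,\p_2$, and let $\ell_1,\ell_2,\varpi_0$ be positive functions on $\Omega$. A function $f$, possibly with values in a Banach space, has \emph{size} $\varpi_0$ and \emph{index} $\sigma'$ if
$$|\p^\alpha f|\le C^{|\alpha|+1}\alpha!^{\sigma'}\ell^{-\alpha}\varpi_0\quad\mbox{on }\Omega,\mbox{ for all }\alpha .$$
We use freely the stability of such pointwise Gevrey bounds under products and composition.

Fix also $\sigma\in]1,2[$, a function $\rho:\Omega\to[1/8,1/2]$, and a function $N\ge2$ of size $N$ and index $1$. A \emph{series} is a sequence $f=(f_j)_{j\ge0}$ of smooth functions. Series are multiplied by the Cauchy product, and a function $f$ is identified with $(f,0,0,\dots)$. Set $\jj=\min(1+j,N)$ and
$$
M_{j,\alpha}=\frac{\rho^j}{\langle j\rangle^2}\prod_{i=1}^2\frac1{\langle\alpha_i\rangle^2\ell_i^{\alpha_i}}\Bigl(\frac{(j+\alpha_i)!}{j!}\Bigr)^\sigma .
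$$
For a weight $\varpi=\varpi_0\jj^a$ we write $f\prec\varpi$ if $|\p^\alpha f_j|\le C\varpi M_{j,\alpha}$ on $\Omega$ for all $j,\alpha$. The best constant $C$ is a complete norm. The truncation, the truncated derivatives and the sum of a series are
$$
(\X f)_j=\psi(j/N)f_j,\qquad(\D_if)_j=\psi(j/N)\,\p_if_{j-1},\qquad\Sigma f=\sum_jf_j ,
$$
where $f_{-1}=0$.

\begin{lemma}\label{alg}
\begin{enumerate}
\item A function of size $\varpi_0$ and index less than $\sigma$ is $\prec\varpi_0$.
\item If $f\prec\varpi$ and $f'\prec\varpi'$, with weights nondecreasing in $j$, then $ff'\prec\varpi\varpi'$ and $\Sigma(ff')=\Sigma f\,\Sigma f'$.
\item If $f\prec\varpi$, then $\X f\prec\varpi$ and $\D_if\prec\varpi\,\jj^\sigma/\ell_i$.
\item If $f\prec\varpi_0\jj^a$, then $\Sigma f$ has size $\varpi_0$ and index $\sigma$, and
$$|\p^\alpha(\Sigma\X f-\Sigma f)|+\ell_i|\p^\alpha(\Sigma\D_if-\p_i\Sigma f)|\le C_\alpha\ell^{-\alpha}\varpi_0e^{-N/4}.$$
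\end{enumerate}
\end{lemma}
\begin{proof}
(1) is clear. For (2), apply the Leibniz rule, the bound $\sum_i\langle i\rangle^{-2}\langle j-i\rangle^{-2}\lesssim\langle j\rangle^{-2}$, and in each variable
$$\binom nl\frac{(i+l)!}{i!}\,\frac{(j-i+n-l)!}{(j-i)!}\le\frac{(j+n)!}{j!}.$$
The latter is the inequality $\binom nl\binom ji\le\binom{j+n}{i+l}$. For (3), the functions $\psi(j/N)$ are $\prec1$ uniformly in $j$ and vanish where $j\ge N$, and $M_{j-1,\alpha+e_i}\lesssim j^\sigma\ell_i^{-1}M_{j,\alpha}$. For (4), use $\rho\le1/2$ and $(j+n)!/j!\le n!\,(1.01)^j\,101^n$. The two differences only involve terms with $j\ge N/2-1$.
\end{proof}

We use the lemma as follows. Given a system of differential equations, we first expand all derivatives by the Leibniz rule. We then replace the derivatives that fall on unknowns by the bounded operators $\D_i$. This gives a fixed point equation for series whose right-hand side is a sum of multilinear terms. If these terms have small total norm on a unit ball, the equation is solved by contraction. By (2) and (4), the sums of the resulting series solve the original system up to an error $O(e^{-N/5})$. Bounds for such exponentially small errors are always meant to include all derivatives of order at most $m$.

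\section{The soliton profile and the emitted wave}\label{section2}
The following proposition provides a localized profile that solves the travelling wave equation up to an exponentially small error, in the variable $\theta=k(x-ct)$. It is proved in the appendix.

\begin{proposition}\label{pro1}
For small $c>0$ there are real even functions $q=q_c(\theta)$ and $r=r_c(\theta)$ with
\begin{equation}\label{eqq}
L_0q+\tfrac12q^2=r,\qquad|\hat q(\xi)|\lesssim\delta e^{-3|\xi|/\delta},\qquad\hat r(1)\sim12\pi K_*\tau^{-1/2}\ \mbox{ as }c\to0 .
\end{equation}
For each small $c_0$ they extend holomorphically to $|c-c_0|\le c_0^2$, where for every $l\ge0$
\begin{gather}
|\p^l(q/c-Q(\delta_0\theta))|+|\p^l(\p_cq-\Lambda_0(\delta_0\theta))|\lesssim\delta_0^{2+l}e^{-\delta_0|\theta|/2},\label{estq}\\
|\p^lr|\lesssim\delta_0\tau_0^{-1/2}e^{-\delta_0|\theta|/2},\qquad\|(\delta^2-\p^2)^{-1}r\|_{L^\infty}\lesssim\tau_0^{-1/2}.\label{estr}
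\end{gather}
\end{proposition}
We set $S_c(x)=q_c(kx)$. Note that $(L_0+q)q'=r'$.

\subsection{Ray coordinates}
Suppose that the soliton is at $y(s)$ at time $s$, with $\dot y=c$ and $\dot c=-F(c)$. The wave emitted at time $s$ travels along the ray, and has the phase, given by
\begin{equation}\label{ray}
x=y(s)+V(t-s),\qquad\theta=k(V-c)(t-s),
\end{equation}
where $c,k,V$ are taken at time $s$. Since $d(kc)=V\,dk$, differentiation gives $\theta_x=k$, $\theta_t=-kc$, $s_x=-1/J$ and $s_t=V/J$, with $J=V-c-\dot V(t-s)$. In the coordinates $(c,\theta)$ we thus have
\begin{equation}\label{vf}
\p_x=k\p_\theta+Y,\quad\p_t=-kc\,\p_\theta-VY,\quad Y=\frac FJ\p_c,\quad J=V-c+\frac{V'F\theta}{k(V-c)} .
\end{equation}
As long as $F$ is unknown, we take \eqref{vf} as the definition of $\p_x$ and $\p_t$. Then
\begin{equation}\label{KU}
\K(U)=k\p_\theta\bigl(L_0U+\tfrac12U^2\bigr)+\mathcal Y(U),
\end{equation}
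where $\mathcal Y$ collects the terms containing $Y$. The part of $\mathcal Y(q)$ that is linear in $F$ is $-F\Lambda$, where
$$
\Lambda=\frac1{V-c}\Bigl[(V-q)\p_cq-\sum_{i+l\in\{2,4\}}(k\p_\theta)^i\p_c(k\p_\theta)^lq\Bigr].
$$
By \eqref{estq}, $\Lambda=\Lambda_0(\delta_0\theta)+O(\delta_0^2e^{-\delta_0|\theta|/2})$. Hence $\int\Lambda q\,d\theta\sim18\sqrt c$.

\subsection{The linearized profile equation}
Call a weight $\varrho(\theta)$ admissible if $\varrho(0)=1$ and $\delta_0/20\le-\mathrm{sgn}(\theta)(\log\varrho)'\le\delta_0/5$. Set $\|f\|_{l,\varrho}=\max_{i\le l}\sup|\p^if|/\varrho$.

\begin{lemma}\label{lin}
There is a linear operator $\mathcal T(c):f\mapsto(v,h,A_+,A_-,F)$, holomorphic in $|c-c_0|\le c_0^2$ and independent of $c_0$, such that $\phi=v+\chi(\theta)(h+A_+e^{i\theta}+A_-e^{-i\theta})$ solves
\begin{equation}\label{eqlin}
k\p_\theta(L_0+q)\phi-F\Lambda=f .
\end{equation}
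Uniformly over admissible weights,
$$\|v\|_{l+5,\varrho}+|h|+|A_\pm|+|F|\lesssim c_0^{-C}\|f\|_{l,\varrho}.$$
If $c$ and $f$ are real, then $v,h,F$ are real and $A_-=\bar A_+$, and we omit $A_-$.
\end{lemma}
\begin{proof}
A fundamental solution of $L_0$ is
$$G(\theta)=-\frac1{k^4(1+\delta^2)}\Bigl(\frac{e^{-\delta|\theta|}}{2\delta}+1_{\theta>0}\sin\theta\Bigr).$$
With $G_1=\p^{-1}G$, we solve for $(\phi,F)\in L^\infty\times\mathbb C$ the system
\begin{equation}\label{inteq}
\phi+G*(q\phi)-k^{-1}FG_1*\Lambda=k^{-1}G_1*f,\qquad c^{-1}\!\int\phi q'=0 .
\end{equation}
Use the variable $\delta_0\theta$ and put $F=\delta_0^3\tilde F$. Since $\|q\|_{L^1}\lesssim\delta_0$, the operator on the left is within $O(\delta_0)$ in norm of
$$(\phi,\tilde F)\mapsto\Bigl(\phi-(1-\p^2)^{-1}(Q\phi-\tilde F\p^{-1}\Lambda_0),\ \int\phi Q'\Bigr).$$
This is a compact perturbation of the identity. An element of its kernel satisfies $(1-\p^2-Q)\phi=-\tilde F\p^{-1}\Lambda_0$. Pairing with $Q'$ gives $\tilde F=0$. Then $\phi$ is a multiple of $Q'$, hence zero. So \eqref{inteq} is uniquely solvable, holomorphically in $c$, and
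\begin{equation}\label{unif}
\|\phi\|_{L^\infty}+\delta_0^{-3}|F|\lesssim\|G_1*f\|_{L^\infty}.
\end{equation}

Now $\phi=k^{-1}G_1*(f+F\Lambda)-G*(q\phi)$. Each of $G,G_1$ is the sum of a function $O(c_0^{-1}e^{-\delta_0|\theta|/2})$ and a combination of $1_{\theta>0}e^{in\theta}$ with $|n|\le1$. If $|f|\le\varrho$, then
$$\int_{-\infty}^\theta e^{in(\theta-\theta')}f(\theta')\,d\theta'=\chi(\theta)e^{in\theta}\hat f(n)+O(\varrho(\theta)/\delta_0).$$
This gives the decomposition of $\phi$ and the bound for $v$. The bounds for the derivatives of $v$ follow from the differential equation \eqref{eqlin}.
\end{proof}

The next lemma gives the emitted wave at first order.

\begin{lemma}\label{tail}
There is a function $\phi_1=v_1+2\chi\re(A_1e^{i\theta})$ such that $e_1:=(L_0+q)\phi_1+r$ and $v_1$ satisfy, for every $l$,
$$|\p^lv_1|\lesssim c^{-C}\tau^{-1/2}e^{-\delta|\theta|/5},\qquad|\p^le_1|\lesssim c^{-C}\tau^{-1}e^{-\delta|\theta|/5}.$$
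The functions $v_1,e_1,A_1$ extend holomorphically to the discs $|c-c_0|\le c_0^2$, with these bounds taken at $c_0$ and $|A_1|\lesssim c_0^{-C}\tau_0^{-1/2}$. Moreover $|A_1|\sim6\pi K_*\tau^{-1/2}$, and
\begin{equation}\label{flux}
\int\bigl(r'\phi_1+\tfrac12q'\phi_1^2\bigr)=-2(k^4+c)|A_1|^2+O(c^{-C}\tau^{-3/2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $(v_1,h_1,A_1,F_1)=\mathcal T(-kr')$, and let $\phi$ be the corresponding function. By \eqref{estr} and \eqref{unif}, $\|\phi\|_{L^\infty}\lesssim\|G*r\|_{L^\infty}\lesssim\tau^{-1/2}$. Pair \eqref{eqlin} with $q$. Since $\int r'q=0$, we get $F_1\int\Lambda q=-k\int\phi r'$, so $F_1=O(c^{-C}\tau^{-1})$. Letting $\theta\to\infty$ in
$$(L_0+q)\phi+r=k^{-1}F_1\p^{-1}\Lambda$$
gives the same bound for $h_1$. Hence $\phi_1=\phi-\chi h_1$ has the stated bounds. By \eqref{inteq},
$$A_1=\frac{\hat r(1)+\widehat{q\phi}(1)}{2ik^4(1+\delta^2)}+O(c^{-C}\tau^{-1}),\qquad|\widehat{q\phi}(1)|\lesssim\delta\tau^{-1/2},$$
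so the asymptotics of $|A_1|$ follow from \eqref{eqq}.

Finally, multiply the definition of $e_1$ by $\phi_1'$ and integrate. The product $\phi_1'L_0\phi_1$ is the derivative of
$$k^4\bigl(\phi_1'''\phi_1'-\tfrac12(\phi_1'')^2\bigr)+\tfrac12k^2(\phi_1')^2-\tfrac12c\phi_1^2 .$$
This tends to $0$ at $-\infty$ and to $-2(k^4+c)|A_1|^2$ at $+\infty$, which proves \eqref{flux}.
\end{proof}

\subsection{The modulation equations}\label{mod}
Ahead of the soliton we look for a solution $w=W(t,x,\vartheta)|_{\vartheta=\theta+\Phi}$, where $\Phi(t,x)$ is real and
\begin{equation}\label{W}
W=h+2\re(Ae^{i\vartheta})+W_2,\qquad W_2=2\re(\beta A^2e^{2i\vartheta})+Z .
\end{equation}
Here $\beta=-\frac12(16k^4-4k^2-c)^{-1}$, $h(t,x)$ is real, $A(t,x)$ is complex, and $Z(t,x)\in H^{m_0+1}(\mathbb T_\vartheta)$ is real and has only Fourier modes $|n|\ge2$. Write $[\,\cdot\,]_n$ for the $n$-th Fourier coefficient in $\vartheta$.

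On $W$, the derivatives $\p_x,\p_t$ of $w$ act as $\p_x+(k+\Phi_x)\p_\vartheta$ and $\p_t+(\Phi_t-kc)\p_\vartheta$. Separating the modes $0$, $\pm1$ and $|n|\ge2$, we get $\K(w)=\K_0+2\re(\K_1e^{i\vartheta})+\K_2$, with
\begin{equation}\label{modeq}
\begin{split}
\K_0&=h_t+\RR_0,\qquad\RR_0=\p_x\bigl(h_{xx}+h_{4x}+\tfrac12[W^2]_0\bigr),\\
\K_1&=(\p_t+V\p_x+\tfrac12V_x)A+i(\Phi_t+V\Phi_x+\mathsf n)A+\RR_1,\qquad\mathsf n=k(h+\beta|A|^2),\\
\K_2&=k\p_\vartheta L_0Z+\RR_2 .
\end{split}
\end{equation}
Call \emph{slow} a derivative $\p_t$ or $\p_x$ that falls on $h,A,Z,\Phi$ or on a function of $c$. Then $\RR_1$ is the sum of
\begin{enumerate}
\item[(a)] terms linear in $A$ with at least two slow derivatives;
\item[(b)] the term $\frac12(\p_x+i\Phi_x)[W^2]_1$;
\item[(c)] the term $ik(\frac12[W^2]_1-hA-\beta|A|^2A)$, which consists of products of $Z$ with $A$, $A^2$, their conjugates, or $Z$.
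\end{enumerate}
By the choice of $\beta$, $\RR_2$ is the sum of
\begin{enumerate}
\item[(d)] terms linear in $Z$, $A^2$ or $\bar A^2$ with at least one slow derivative;
\item[(e)] products of $h+W_2$ with a component of $W$, possibly differentiated.
\end{enumerate}
Each term has at most five factors $\Phi$ and at most five derivatives in $\vartheta$. On the modes $|n|\ge2$, the inverse of $k\p_\vartheta L_0$ gains five derivatives and is holomorphic near $c=0$.

\section{The approximate solution close to the soliton}\label{section3}
In this section $\Phi=0$. We use Section \ref{spaces} with $\p_1=\p_c$, $\p_2=\p_\theta$ and
\begin{gather*}
R=\tau^{1-10\eta},\qquad\Omega=\{0<c<c_*,\ 0\le\theta\le R\},\qquad\sigma=1+\kappa,\\
\ell_1=\tau^{-\kappa},\qquad\ell_2=R,\qquad N=\tau^{1-20\eta},\qquad\rho=\tfrac18e^{\theta/R}.
\end{gather*}
By the Cauchy estimates, the holomorphic functions of Section \ref{section2} have index $1$ in $c$.

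\begin{proposition}\label{pro2}
If $c_*$ is small, there exist real functions $F(c)$ and $v_*(c,\theta)$, and a profile $W$ of the form \eqref{W} on $\Omega$, with the following properties.
\begin{enumerate}
\item $F,h,A,Z$ have index $1+\kappa$ and sizes $\tau^{-1+\eta}$, $\tau^{-1+\eta}$, $c^{-C}\tau^{-1/2}$, $\tau^{-3/2+3\eta}$. For $l\le m_0$ and $\theta\in\R$,
$$|\p_c^n\p_\theta^lv_*|\le C_n\tau^{-1/2+(n+1)\kappa}e^{-\delta|\theta|/10}.$$
\item $\K_0,\K_1,\K_2$ are $O(e^{-N/5})$ on $\Omega$. The function $U=q+v_*+\chi(\theta)w$ satisfies $\K(U)=O(e^{-N/5})$ for $|\theta|\le R/2$.
\item $F(c)\sim4\pi^2K_*^2\,c^{-1/2}\tau^{-1}$ as $c\to0$.
\end{enumerate}
\end{proposition}

The growth of $\rho$ in $\theta$ lets an integration recover the factor $\jj$ lost in a derivative.

\begin{lemma}\label{int1}
Let $If=\int_0^\theta f$. If $f\prec\varpi$ and $\varpi$ does not depend on $\theta$, then $If\prec\varpi R/\jj$.
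\end{lemma}
\begin{proof}
For $\alpha_2=0$, use $\int_0^\theta\rho^j\lesssim R\rho^j/(1+j)$. For $\alpha_2\ge1$, use $M_{j,\alpha-e_2}\lesssim RM_{j,\alpha}/(1+j)$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{pro2}.}
\emph{Step 1. The system.} The unknowns are series $F,h_b,A_b$ in the variable $c$, series $h',A',Z$ on $\Omega$, and a series $v(c,\theta)$ defined for all $\theta\in\R$. Their terms vanish where $j\ge N$. We put
$$h=h_b+Ih',\qquad A=A_1+A_b+IA',\qquad v_*=v_1+v .$$
Then $U=q+\phi_1+\phi+\chi\tilde w$, where
$$\phi=v+\chi\bigl(h_b+2\re(A_be^{i\theta})\bigr),\qquad\tilde w=Ih'+2\re(IA'\,e^{i\theta})+W_2|_{\vartheta=\theta}.$$
The operator $\p_\theta L_0$ annihilates $1$ and $e^{\pm i\theta}$. So \eqref{eqq} and \eqref{KU} give
\begin{equation}\label{inner}
\K(U)-\chi\K(w)=k\p_\theta(L_0+q)\phi-F\Lambda+\RR,
\end{equation}
with
\begin{align*}
\RR={}&k\p_\theta e_1+[k\p_\theta L_0,\chi]\tilde w+k\p_\theta(\chi q\tilde w)+\tfrac k2\bigl(\p_\theta((U-q)^2)-\chi\p_\theta(w^2)\bigr)\\
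&+\bigl(\mathcal Y(U)-\chi\mathcal Y(w)+F\Lambda\bigr).
\end{align*}
In view of \eqref{vf}, \eqref{modeq} and \eqref{inner}, we solve
\begin{equation}\label{sys1}
\begin{aligned}
kc\,h'&=\X(\RR_0-VYh),&k(V-c)A'&=-\X(\tfrac12V_xA+i\mathsf nA+\RR_1),\\
k\p_\vartheta L_0Z&=-\X\RR_2,&(v,h_b,A_b,F)&=-\mathcal T\X\bigl(\psi(\theta/R)\RR\bigr).
\end{aligned}
\end{equation}
In the first three equations we replace $\p_\theta h,\p_\theta A$ by $h',A'$, and all other derivatives $\p_c,\p_\theta$ of unknowns by $\D_1,\D_2$. In the last equation we only replace $\p_c$ by $\D_1$. The operator $\mathcal T$ acts term by term.

We work in the unit ball for the weights
\begin{gather*}
F,h_b,A_b\prec\tau^{-1+\eta},\qquad\p_\theta^lv\prec\tau^{-1+\eta}e^{-\delta|\theta|/10}\quad(l\le m_0),\\
A',Z\prec\varpi:=\tau^{-3/2+3\eta}\jj^{1/2},\qquad h'\prec\varpi':=\tau^{-2+4\eta}\jj .
\end{gather*}
For $F,h_b,A_b$ we take $\rho=1/8$. For $v$, and throughout Step 3, the relation $\prec$ refers to derivatives in $c$ only. There $\theta$ is a parameter, and $\rho$ is extended by constants outside $0\le\theta\le R$.

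We show that each term of \eqref{sys1} obeys the bound of the corresponding unknown with an extra factor $\tau^{-\eta+C\kappa}$. In Steps 2 and 3 we omit the factors $\tau^{C\kappa}$, which absorb all powers of $c$ and of $\jj^{\sigma-1}$.

\smallskip\emph{Step 2. The first three equations.} Since $F\theta\prec\tau^{-9\eta}$, $J^{-1}$ is a convergent geometric series and $J^{-1}\prec1$. By Lemma \ref{alg}, applying $Y$ to a monomial costs a factor $\tau^{-1+\eta}\jj$. It costs only $\tau^{-1+\eta}$ when it falls on a known function. Any slow derivative costs at most $\jj/R\le\tau^{-10\eta}$.

We have $\varpi,\varpi'\le\tau^{-1-7\eta}$. Lemma \ref{int1} gives
$$IA'\prec\tau^{-1/2-7\eta}\jj^{-1/2},\qquad Ih'\prec\tau^{-1-6\eta}.$$
Hence $A\prec\tau^{-1/2}$, $h\prec\tau^{-1+\eta}$ and $W_2\prec\tau^{-1}$. The three terms of $A$ contribute $\tau^{-3/2+\eta}$, $\tau^{-2+2\eta}\jj$ and $\tau^{-3/2-6\eta}\jj^{1/2}$ to $YA$. Therefore
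$$YA\prec\tau^{-2\eta}\varpi,\qquad Yh\prec\tau^{-2\eta}\varpi'.$$
So the first slow derivatives of $A$ and $h$ are $\prec\varpi$ and $\prec\varpi'$, and each further one gains $\tau^{-10\eta}$.

In $\RR_0$, the linear terms are $\prec\tau^{-20\eta}\varpi'$. Next, $\p_x|A|^2\prec\tau^{-1/2}\varpi\le\tau^{-\eta}\varpi'$. The other quadratic terms are $\prec\tau^{-2+2\eta}\jj/R$.

In the second and third equations, $V_xA$, $\mathsf nA$ and the terms (b), (e) are $\prec\tau^{-3/2+\eta}\le\tau^{-2\eta}\varpi$. The terms (a), (c), (d) are $\prec\tau^{-10\eta}\varpi$.

\smallskip\emph{Step 3. The last equation.} For $j\le N$ and $l\le m_0$ we have $M_{j,(n,l)}\lesssim M_{j,(n,0)}$, because $N^\sigma\le R$. So the exact derivatives in $\theta$ that occur here cost nothing. Estimating $I$ by the length of the interval, we obtain
$$\tilde w\prec\tau^{-1}\langle\theta\rangle,\qquad w\prec\tau^{-1/2},\qquad Yw\prec\tau^{-1}.$$

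Every monomial of $\RR$ is supported in $1/2\le\theta\le1$ or contains one of the localized factors $q,e_1,v_1,v$. The first four terms of $\RR$ are thus $\prec\tau^{-1}e^{-\delta|\theta|/10}$. In the last term, the monomials of $\mathcal Y(q)+F\Lambda$ have at least two factors $F$, possibly differentiated, so they are $\prec\tau^{-1-8\eta}e^{-\delta|\theta|/10}$. Each remaining monomial contains an operator $Y$ and one of $v_1,v,w$. If $Y$ falls on $w$, we use the bound above. If it falls on $v$, it gains $\tau^{-19\eta}$. If it falls on a known function, it gains $\tau^{-1+\eta}$. Since $\RR$ has order at most four in $\theta$, we conclude that
$$\p_\theta^l\bigl(\psi(\theta/R)\RR\bigr)\prec\tau^{-1}e^{-\delta|\theta|/10},\qquad l\le m_0-5 .$$

For $j\le N$ the weight $e^{-\delta|\theta|/10}(8\rho)^j$ is admissible, because $N/R\ll\delta$. At each point $c_0$, Lemma \ref{lin} and the Cauchy estimates bound $\p_c^n\mathcal T$ by $Cc_0^{-C-2n}n!$ for all these weights. The Leibniz estimate of Lemma \ref{alg} then gives the bounds for $v,h_b,A_b,F$ with the extra factor $\tau^{-\eta}$.

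So \eqref{sys1} is solved by contraction if $c_*$ is small. From now on the unknowns denote the sums of the corresponding series. Properties (1) and (2) follow from Lemma \ref{alg} and \eqref{inner}.

\smallskip\emph{Step 4. The decay rate.} Write $U=q+\phi_1+\phi_2$. By Step 3, $\phi_2=O(\tau^{-1+\eta}\langle\theta\rangle)$. By (1), $\mathcal Y(U)=-F\Lambda+O(\tau^{-3/2+2\eta})$. Also
$$L_0U+\tfrac12U^2=r+(L_0+q)(\phi_1+\phi_2)+\tfrac12(\phi_1+\phi_2)^2.$$
Multiply \eqref{KU} by $\psi(2\theta/R)q$ and integrate by parts, using $\int rq'=0$ and $(L_0+q)q'=r'$. This gives
$$F\int\Lambda q=-k\int\bigl(r'\phi_1+\tfrac12q'\phi_1^2\bigr)+O(\tau^{-5/4}).$$
By Lemma \ref{tail}, $18\sqrt c\,F\sim2(6\pi K_*)^2\tau^{-1}$, which is (3).\qed

\section{The approximate solution far from the soliton}\label{section4}
Fix a small solution $c(s)$ of $\dot c=-F(c)$ on $[0,\infty[$, and let $y(s)=\int_0^sc$. We now view $\tau$ and $R$ as functions of $s$. Proposition \ref{pro2} gives $\dot\tau\asymp\log^4\tau$. Hence, for large $s$,
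\begin{equation}\label{cs}
\tau\asymp s\log^4s,\qquad c\sim\frac{4\pi^2}{\log^2s},\qquad-\dot c\asymp\frac1{s\log^3s},\qquad y\asymp\frac s{\log^2s}.
\end{equation}

\begin{proposition}\label{pro3}
Let $T$ be large and $T_1=T+2R(T)$. There is a real function $u_a\in C([T_1,\infty[;H^{m+5})\cap C^1([T_1,\infty[;H^m)$ such that, for $t\ge T_1$,
\begin{equation}\label{res}
\|\K(u_a)(t)\|_{H^m}\le\exp(-t^{1-200\gamma}).
\end{equation}
Moreover, $p=u_a-S_{c(t)}(x-y(t))$ satisfies
\begin{equation}\label{estp}
\|\p_{t,x}^\alpha p(t)\|_{L^4\cap L^\infty}\le t^{-1/5}\quad(|\alpha|\le m+1),\qquad\|p(T_1)\|_{H^m}\le T_1^{-\eta}.
\end{equation}
\end{proposition}

All constants in this section are independent of $T$. The radiation is switched on after time $T$, but the shelf extends ahead of all the rays. We therefore extend the ray coordinates. Let $\chi_1$ be a nondecreasing cutoff on $[1/2,\infty[$ with $\chi_1(1/2)=0$, $\chi_1'(1/2)>0$ and $\chi_1=1$ on $[1,\infty[$. On
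$$\Omega=\{(s,x):\ s\ge T/2,\ x\ge y(s)\}$$
let $\p_1,\p_2$ be the derivatives in $s$ and $x$, and set
$$t=s+b(s)(x-y(s)),\qquad b=\frac{\chi_1(s/T)}V,\qquad\mathcal J=s\,\p_1t,\qquad d=\frac{x-y(s)}{R(s)}.$$
For $s\ge T$ this is \eqref{ray}, with $\mathcal J=sJ/V$ and $\theta/R=(1+O(c))d$. By \eqref{cs}, $1/(s\log^3s)\lesssim\dot b\lesssim1/s$. Hence
$$x/\log^3s\lesssim\mathcal J\lesssim x\log^2s .$$
So $(s,x)\mapsto(t,x)$ is a diffeomorphism of $\Omega$ onto $\{t\ge T/2,\ x\ge y(t)\}$, and
\begin{equation}\label{vf2}
\p_t=s\mathcal J^{-1}\p_1,\qquad\p_x=\p_2-b\,\p_t,\qquad\p_t+V\p_x=V\p_2\ \mbox{ for }s\ge T.
\end{equation}
Note that $s\lesssim x\log^2x$ on $\Omega$. We now use Section \ref{spaces} with
\begin{gather*}
\sigma=1+\eta,\qquad\ell_1=s^{1-20\eta},\qquad\ell_2=x^{1-20\eta},\\
N=x^{1-100\gamma},\qquad\rho=\tfrac14\exp(s^{-20\eta}-x^{-20\eta}).
\end{gather*}

\begin{lemma}\label{int2}
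For $f$ vanishing where $d\le1/8$, let $I_if$ be the solution of $\p_iI_if=f$ that vanishes there too. Let $a\ge0$. If $f\prec x^as^{-1-20\eta}\jj$, then $I_1f\prec x^a$. If $f\prec x^{a-1-20\eta}\jj$, then $I_2f\prec x^a$.
\end{lemma}
\begin{proof}
The function $d$ decreases in $s$ and increases in $x$. So $I_1$ integrates over larger values of $s$, $I_2$ integrates over smaller values of $x$, and both commute with derivatives. For $\alpha_i\ge1$, use $M_{j,\alpha-e_i}\lesssim\ell_iM_{j,\alpha}/(1+j)$. For $\alpha_i=0$, the other scale is constant along the path, and
$$(1+j)\int_s^\infty(s')^{-1-20\eta}\rho^j\,ds'+(1+j)\int_1^x(x')^{-1-20\eta}\rho^j\,dx'\lesssim\rho(s,x)^j .\qedhere$$
\end{proof}

\noindent{\bf Proof of Proposition \ref{pro3}.}
\emph{Step 1. The known functions.} The formula $c^{(n)}=(-F\p_c)^nc$ and Proposition \ref{pro2} give
$$|c^{(n)}(s)|\le\tau^{-\kappa}C^nn!^{1+\kappa}s^{-(1-2\eta)n},\qquad n\ge1.$$
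Indeed, the inequality $\prod n_i!\le(\sum n_i)!$ reduces this to the analytic case. It follows that $b$ and the functions of $c$ that are holomorphic near $0$ have size $1$, and that the powers $\mathcal J^a$ have size $\mathcal J^a$. All have index $1+\kappa<\sigma$.

Define $(h^0,A^0,Z^0)$ by multiplying the functions $(h,A,Z)(c(s),\theta)$ of Proposition \ref{pro2} by
$$\chi\bigl((s-T)/R(T)\bigr)\,\psi(2d).$$
A superscript $0$ indicates that a quantity is computed from this profile with zero phase correction. Where $d\le1$ we have $\ell_1,\ell_2\le R$. So $h^0,A^0,Z^0$ keep their sizes and index in the present coordinates. It follows that $\K_0^0$ has size $x^{-2+C\eta}$, and that $\K_1^0,\K_2^0$ have size $x^{-3/2+C\eta}$.

For $s\ge T$ put
$$E=\mathcal J^{1/2}\exp\Bigl(\frac iV\int_{y(s)}^x\mathsf n^0(s,x')\,dx'\Bigr).$$
The integral has size $R\tau^{-1+\eta}\le1$. Hence $E^{\pm1}$ have size $\mathcal J^{\pm1/2}$. Since $V\p_2J=-\dot V=JV_x$, we have
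\begin{equation}\label{K1}
\K_1=VE^{-1}\p_2(EA)+\RR_1\qquad\mbox{whenever}\quad V\p_2\Phi=\mathsf n^0-\mathsf n .
\end{equation}

\emph{Step 2. The system.} Write $(h,A,Z)=(h^0+\tilde h,A^0+\tilde A,Z^0+\tilde Z)$ and
$$f_i=\RR_i-\RR_i^0+\chi(4d)\K_i^0,\qquad i=0,1,2.$$
With the convention of Section \ref{spaces}, we solve
\begin{equation}\label{sys2}
\begin{aligned}
\tilde h&=-I_1(s^{-1}\mathcal Jf_0),&\tilde A&=-E^{-1}I_2(V^{-1}Ef_1),\\
\tilde Z&=-(k\p_\vartheta L_0)^{-1}f_2,\qquad&\Phi&=I_2\bigl(V^{-1}(\mathsf n^0-\mathsf n)\bigr).
\end{aligned}
\end{equation}
All four unknown series vanish for $d\le1/8$, and $\tilde A,\tilde Z$ also vanish for $s\le T+R(T)/2$. The phase $\Phi$ is only needed, and only defined, for $s\ge T$. The system preserves these conditions. We work in the unit ball for
$$\tilde A\prec x^{-1/2+\gamma},\qquad\tilde h\prec x^{-1+3\gamma},\qquad\Phi\prec x^{4\gamma},\qquad\tilde Z\prec x^{-1-50\gamma}.$$
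The functions $A^0,h^0,Z^0$ satisfy the same bounds.

We omit factors $x^{C\eta}$. By \eqref{vf2}, a slow derivative costs $\jj/x\le x^{-100\gamma}$. The factors $\Phi$ in one term cost at most $x^{20\gamma}$. The terms (a)--(e) of Section \ref{mod} are therefore bounded, in this order, by
$$x^{-3/2-79\gamma}\jj,\quad x^{-3/2-92\gamma},\quad x^{-3/2-49\gamma},\quad x^{-1-78\gamma},\quad x^{-3/2+4\gamma}.$$
Moreover $\RR_0\prec x^{-2+2\gamma}\jj$, the largest term being $\p_x|A|^2$. Hence
$$f_0\prec x^{-2+2\gamma}\jj,\qquad f_1\prec x^{-3/2}\jj,\qquad f_2\prec x^{-1-78\gamma},\qquad\mathsf n-\mathsf n^0\prec x^{-1+3\gamma}.$$
By Lemma \ref{int2}, the right-hand sides for $\tilde A,\tilde h,\Phi,\tilde Z$ are $\prec x^{-1/2}$, $x^{-1+2\gamma}$, $x^{3\gamma}$, $x^{-1-78\gamma}$. Each gains at least $x^{-\gamma+C\eta}$. So \eqref{sys2} is solved by contraction for large $T$.

We pass to the sums of the series. By \eqref{modeq} and \eqref{K1},
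\begin{equation}\label{resfar}
\K_i=\psi(4d)\K_i^0+O(e^{-N/5}),\qquad i=0,1,2 .
\end{equation}
We also need a sharper bound for $A$. The function $\K_1^0$ is $O(c^{-C}\tau^{-1/2}/R)$ and is supported in $d\le1/2$. The rest of $\Sigma f_1$ is $O(x^{-3/2-40\gamma})$. Integrating the equation for $\tilde A$ gives
\begin{equation}\label{sharpA}
|A|\lesssim x^{-1/2}\log^Cx .
\end{equation}

\emph{Step 3. Gluing.} The coordinates \eqref{ray} remain valid for $-1\le d\le0$, since $J$ is close to $2$ there. For $t\ge T_1$ set
$$u_a=\psi(8d)(q+v_*)+\chi(\theta)w,\qquad w=W|_{\vartheta=\theta+\Phi}.$$
It is understood that $u_a=0$ to the left of $\{d=-1/8\}$, and that $u_a=h$ where $s\le T$.

If $t\ge T_1$ and $|d|\le1/4$, then $s\ge T+R(T)$. So $W^0$ is the profile of Proposition \ref{pro2} there, and the first term in \eqref{resfar} is $O(\exp(-\tau^{1-20\eta}/5))$. For $|d|\le1/16$, $u_a$ is the function $U$ of that proposition. For $|d|\ge1/16$ the first term of $u_a$ is $O(e^{-\delta R/200})$. Since $x\gtrsim t/\log^2t$ on the support of $u_a$, \eqref{res} follows.

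For $|d|\le1/8$ we have $|t-s|\lesssim|\theta|$ and $\theta=k(c(s))(x-y(t))+O(\theta^2/t)$. So $\psi(8d)(q+v_*)-S_{c(t)}(x-y(t))$ is $O(t^{-2/5})$ in $L^2\cap L^\infty$, with its derivatives of order at most $m+1$. By \eqref{sharpA} and the sizes of the other unknowns,
$$|\p_{t,x}^\alpha w|\lesssim1_{\{x\le y(t)+3(t-T)\}}\,x^{-1/2}\log^Cx+x^{-1+3\gamma},\qquad|\alpha|\le m+6 .$$
This gives the regularity of $u_a$ and the first bound in \eqref{estp}. At $t=T_1$ the first term lives on an interval of length $6R(T)$. Hence $\|\chi w(T_1)\|_{H^m}^2\lesssim T^{-10\eta}\log^CT$, and the second bound follows.\qed

\section{Proof of Theorem \ref{theo2}}
\subsection{Growth of the linearized flow}
Fix a small $c$ and write $S=S_c$. In the moving frame, the flow linearized at $S$ is generated by
$$\mathcal L=\p_x\mathcal H,\qquad\mathcal H=c+D^2-D^4-S .$$

\begin{proposition}\label{pro4}
Let $\lambda=\tau^{-\nu}$. For small $c$ and all $t\in\R$, $\|e^{t\mathcal L}\|_{H^m\to H^m}\lesssim\lambda^{-4}e^{\lambda|t|}$.
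\end{proposition}
\begin{proof}
In this proof $\|\cdot\|$ is the $H^{-1/2}$ norm. We first show that
\begin{equation}\label{resolv}
\|z\|\le\lambda^{-4}\|f\|\qquad\mbox{if}\quad(\mu-\mathcal L)z=f,\quad|\re\mu|\ge\lambda,\quad z\in H^{9/2}.
\end{equation}
We cut the frequency axis at points where $\mu-\mathcal L$ is elliptic, and use a different conserved form on each piece.

\smallskip\emph{Decoupling.} Let $\xi_0=1/20$ if $|\im\mu|\ge1/100$, and $\xi_0=1/2$ otherwise. In both cases $|\mu-i\xi(c+\xi^2-\xi^4)|\gtrsim1$ on $I=\{||\xi|-\xi_0|\le1/20\}$. By \eqref{eqq}, $|\hat S(\xi)|\lesssim\delta e^{-2|\xi|/\delta}$, so $\|e^{|\xi|/\delta}\hat S\|_{L^1}\lesssim c$.

On the Fourier side, the compression of $\mu-\mathcal L$ to $L^2(I)$ is therefore invertible by a Neumann series. This remains true with the weight $\exp(\mathrm{dist}(\xi,\R\setminus I)/\delta)$. We apply the unweighted bound to $\hat f$, and the weighted one to the contribution of $\hat z$ outside $I$. On $I'=\{||\xi|-\xi_0|\le1/40\}$ this gives
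$$\|\hat z\|_{L^2(I')}\lesssim\mathcal E:=\|f\|+e^{-1/(40\delta)}\|z\| .$$

Let $\Pi_0,\Pi_\pm$ be the sharp projections on $|\xi|\le\xi_0$ and $\pm\xi>\xi_0$, and let $z_i=\Pi_iz$. The Fourier kernel of $[\Pi_i,\mathcal L]$ is bounded by $|\xi\hat S(\xi-\xi')|$. It vanishes unless $\xi_0$ or $-\xi_0$ lies between $\xi$ and $\xi'$. In that case $|\xi|,|\xi'|\le1+|\xi-\xi'|$, and either $\xi'\in I'$ or $|\xi-\xi'|\ge1/40$. Hence
\begin{equation}\label{pieces}
\|(\mu-\mathcal L)z_i\|\lesssim\mathcal E,\qquad i=0,\pm .
\end{equation}

\emph{High frequencies.} Pair $(\mu-\mathcal L)z_\pm$ with $D^{-1}z_\pm$. Since $\re(\mathcal Lz_\pm,D^{-1}z_\pm)=0$, we get $\lambda\|z_\pm\|\lesssim\mathcal E$.

\smallskip\emph{Low frequencies.} If $\hat\zeta$ is supported in $[-1/2,1/2]$ and $\zeta\perp S'$, then
\begin{equation}\label{coer}
c\|\zeta\|_{L^2}^2\lesssim(\mathcal H\zeta,\zeta)+c^{-C}|(\zeta,S)|^2 .
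\end{equation}
To see this, recall from \cite{We} that $1-\p^2+\mathcal V\gtrsim1-\p^2$, where
$$\mathcal V=-Q+C(\cdot,Q)Q+C(\cdot,Q')Q'$$
with $C$ large. Rescale $x$ by $\sqrt c$. The constant coefficient part of $\mathcal H/c$ has symbol $1+\xi^2-c\xi^4$. For $c\xi^2\le1/4$ this is at least $B_c(\xi)^{-2}:=1+\xi^2/(1+2c\xi^2)$. As $c\to0$, $B_c\to B_0$ uniformly, and the rescaled profile $S/c$ tends to $Q$ in $H^1$. So the strict positivity of $1+B_0\mathcal VB_0$ persists, and \eqref{coer} follows.

Pair $(\mu-\mathcal L)z_0$ with $\mathcal Hz_0$ and with $S$. Since $\mathcal HS'=-\p_x(r(kx))$, we obtain
$$|(\mathcal Hz_0,z_0)|\lesssim\lambda^{-1}\mathcal E\|z_0\|,\qquad|(z_0,S)|\lesssim\lambda^{-1}\mathcal E .$$
Write $z_0=a\Pi_0S'+\zeta$ with $\zeta\perp S'$. Then $(\zeta,S)=(z_0,S)$ by parity. By \eqref{estr} and the decay of $\hat S$, $\|a\mathcal H\Pi_0S'\|_{L^2}\lesssim\mathcal E$. Applying $\Pi_0$ in \eqref{pieces} gives $\lambda\|z_0\|\lesssim\mathcal E+\|\zeta\|$. With \eqref{coer} we deduce
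$$\lambda^2\|z_0\|^2\lesssim c^{-C}\bigl(\lambda^{-1}\mathcal E\|z_0\|+\lambda^{-2}\mathcal E^2\bigr).$$
Altogether $\|z\|\lesssim c^{-C}\lambda^{-3}\mathcal E$. Now $e^{-1/(40\delta)}\sim\tau^{-1/(80\pi)}$ and $3\nu<1/(80\pi)$. So the term $\|z\|$ in $\mathcal E$ can be absorbed, which proves \eqref{resolv}.

\smallskip\emph{Conclusion.} By the energy estimate, $\mathcal L$ generates a group on $H^{-1/2}$ with norm at most $Ce^{C|t|}$, uniformly in $c$. By \eqref{resolv} and connectedness, the resolvent exists and is bounded by $\lambda^{-4}$ for $|\re\mu|\ge\lambda$. Let $z(t)=e^{t\mathcal L}z(0)$. The Paley--Wiener theorem, applied to the Laplace transform of $\chi(t)z(t)$, gives
$$\|e^{-\lambda t}\chi z\|_{L^2_tH^{-1/2}}\le\lambda^{-4}\|e^{-\lambda t}\chi'z\|_{L^2_tH^{-1/2}}\lesssim\lambda^{-4}\|z(0)\| .$$
With the bound on unit time intervals, this proves the claim in $H^{-1/2}$ for $t\ge0$. Negative times are treated in the same way. Commuting with powers of $\mathcal L$ gives the claim in $H^{5l-1/2}$, and interpolation gives it in $H^m$.
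\end{proof}

\subsection{Construction of the solution}
We look for $u=u_a+z$, where
\begin{equation}\label{eqz}
z_t+z_{3x}+z_{5x}+(bz)_x+zz_x=f,\qquad b=u_a,\quad f=-\K(u_a).
\end{equation}
On an interval $I=[n-1,n]$ set $\|b\|_{\mathcal B}=\|b\|_{L^4_xL^\infty_I}+\|b\|_{L^\infty_IW^{m+1,\infty}}$.

\begin{lemma}\label{unit}
Let $\|b\|_{\mathcal B}$, $\|b_0\|_{\mathcal B}$, $\|z(n)\|_{H^m}$ and $\|f\|_{L^1_IH^m}$ be small. Then the equation in \eqref{eqz} has a solution on $I$, with $\|z\|_{L^\infty_IH^m}\lesssim\|z(n)\|_{H^m}+\|f\|_{L^1_IH^m}$. If $z^0$ solves the homogeneous linear equation with potential $b_0$ and $z^0(n)=z(n)$, then
$$\|z-z^0\|_{L^\infty_IH^m}\lesssim\bigl(\|b-b_0\|_{\mathcal B}+\|z(n)\|_{H^m}\bigr)\|z(n)\|_{H^m}+\|f\|_{L^1_IH^m}.$$
\end{lemma}
\begin{proof}
On frequencies $|\xi|\ge2$, the free evolution maps $H^{-2}$ to $L^\infty_xL^2_t$ by Kato smoothing \cite{KPV}. It also maps $L^2$ to $L^2_xL^2_I$, hence $H^{-1}$ to $L^4_xL^2_I$. On low frequencies the last bound follows from the Bernstein inequality. The free evolution also maps $H^6$ to $L^4_xL^\infty_I$, by Sobolev embedding in $t$ and $x$. So the norm
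$$\|z\|_{\mathcal X}=\|z\|_{L^\infty_IH^m}+\|\p_x^{m+1}z\|_{L^4_xL^2_I}+\|z\|_{L^4_xL^\infty_I}$$
is controlled by data in $H^m$ and, by the Minkowski inequality, by forcing in $L^1_IH^m$. The Leibniz and H\"older inequalities give
$$\|(bz)_x\|_{L^1_IH^m}\lesssim\|b\|_{\mathcal B}\|z\|_{\mathcal X},\qquad\|(z\tilde z)_x\|_{L^1_IH^m}\lesssim\|z\|_{\mathcal X}\|\tilde z\|_{\mathcal X}.$$
The lemma follows by contraction in $\mathcal X$ and by subtracting the two equations.
\end{proof}

Let $a(t)=\exp(-t^{1-\nu/2})$. Take $t_0\in T_1+\mathbb N$ and suppose that $\|z(t_0)\|_{H^m}\le a(t_0)$. Put $\Delta=\lfloor t_0^\nu\rfloor$. On the window $\max(T_1,t_0-\Delta)\le t\le t_0$ we freeze the soliton:
$$b_0=S_{c(t_0)}\bigl(x-y(t_0)-c(t_0)(t-t_0)\bigr).$$
By \eqref{cs} and \eqref{estp}, $\|b-b_0\|_{\mathcal B}\lesssim t_0^{-1/5}$ on each unit subinterval. By \eqref{res}, $\|f\|_{H^m}\le a(t_0)$, because $\gamma\ll\nu$. By Proposition \ref{pro4}, the propagators of the frozen equation are bounded by $t_0^{5\nu}$ on the window.

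We apply Lemma \ref{unit} on successive unit intervals and propagate the errors with the frozen flow. Let $M$ be the largest value of $\|z\|_{H^m}$ at the endpoints reached so far. As long as $M\le t_0^{-1/5}$, the value at the next endpoint is at most
$$t_0^{5\nu}a(t_0)+Ct_0^{6\nu}\bigl(t_0^{-1/5}M+a(t_0)\bigr).$$
By induction, $z$ exists on the whole window, and there
$$\|z(t)\|_{H^m}\le t_0^{7\nu}a(t_0)\le a(t_0-\Delta).$$
The last inequality holds for large $T$, since $t_0^{1-\nu/2}-(t_0-\Delta)^{1-\nu/2}\gtrsim t_0^{\nu/2}$. We can therefore pass to the next window.

Starting from $z(T_1+n)=0$, we obtain solutions of \eqref{eqz} on $[T_1,T_1+n]$ with $\|z(t)\|_{H^m}\le e^{-\sqrt t}$. As $n\to\infty$, a subsequence converges weakly-$*$ in $L^\infty_{loc}H^m$ and, by the equation, locally uniformly. The limit gives a solution $u$ of $(K_1)$ on $[T_1,\infty[$ with
$$\|u(t)-u_a(t)\|_{H^m}\le e^{-\sqrt t}.$$
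Solutions in $L^\infty_{loc}H^m$ are unique by the $L^2$ energy estimate. So the local theory shows that $u$ is continuous in $H^m$.

Given a small $\varepsilon$, choose $T$ such that $c(T_1)=\varepsilon$. Set
$$u_\varepsilon(t,x)=\varepsilon^{-1}u\bigl(T_1+\varepsilon^{-3/2}t,\ y(T_1)+\varepsilon^{-1/2}x\bigr),\qquad c_\varepsilon(t)=\varepsilon^{-1}c(T_1+\varepsilon^{-3/2}t).$$
Then $u_\varepsilon$ solves $(K_\varepsilon)$, and \eqref{law} is Proposition \ref{pro2} (3). By \eqref{estq},
$$\|c^{-1}S_c(\cdot/\sqrt c)-Q\|_{H^m}\lesssim c .$$
By \eqref{cs}, the errors in \eqref{estp} are smaller than any power of $c(t)$, and so is $u-u_a$. This gives \eqref{shape} and completes the proof of Theorem \ref{theo2}.

\subsection{Proof of Theorem \ref{theo1}}
By \eqref{cs}, $\log T_1\sim2\pi/\sqrt\varepsilon$ as $\varepsilon\to0$, and
$$\frac{2\pi}{\sqrt{c_\varepsilon(t)}}=(1+o(1))\sqrt\varepsilon\,\log(T_1+\varepsilon^{-3/2}t)\qquad\mbox{as }T_1+\varepsilon^{-3/2}t\to\infty .$$
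In case (1) the right-hand side tends to $\max(2\pi,L)$. In case (2) we get $c_\varepsilon(t)\sim4\pi^2/(\varepsilon\log^2t)$. Both statements now follow from \eqref{shape} and $\|Q_c\|_{L^\infty}=3c$.

\section{Appendix: Proof of Proposition \ref{pro1}}
We solve the equation in \eqref{eqq} with
$$r=\tfrac12\mathfrak b(D)(q^2),\qquad\mathfrak b(\xi)=\exp\bigl(-(\xi^2-1)^2/\delta^2\bigr).$$
Fix a small $c_0$, and put $q=cP(\delta_0\theta)$ and $\lambda=\delta/\delta_0$. The equation becomes
\begin{equation}\label{eqP}
\hat P=\frac{\mathfrak m}{4\pi}\,\hat P*\hat P,\qquad\mathfrak m(\zeta)=\mathfrak m_\lambda(\zeta)\,\frac{1-\mathfrak b(\delta_0\zeta)}{1-\delta_0^2\zeta^2},\qquad\mathfrak m_\lambda=\frac{\lambda^2}{\lambda^2+\zeta^2}.
\end{equation}
We work in the strip $|\im\zeta|\le1/2$, and write $z=|\re\zeta|$ and $\mathfrak d(z)=(|1-\delta_0z|+\delta_0)^{-1}$. For $\lambda$ in a small fixed complex disc around $1$,
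\begin{equation}\label{symb}
|\mathfrak b(\delta_0\zeta)|\lesssim e^{-(z-1/\delta_0)^2/2},\qquad|\mathfrak m-\mathfrak m_\lambda|\lesssim\delta_0^2\,\mathfrak d(z)\le\delta_0 .
\end{equation}
The second bound is checked separately for $\delta_0z\le1/2$, $1/2\le\delta_0z\le2$ and $\delta_0z\ge2$. Recall that $\hat Q(\zeta)=12\pi\zeta/\sinh(\pi\zeta)$.

\smallskip\emph{Step 1. Existence.} Let $\mathcal A$ be the convolution algebra of even functions that are holomorphic in the strip and continuous up to its boundary, with norm $\sup\langle z\rangle^2e^{3z}|f|$. The function $\lambda^{-1}\hat Q(\cdot/\lambda)$ solves \eqref{eqP} with $\mathfrak m_\lambda$ in place of $\mathfrak m$. It decays like $e^{-3.1z}$, so it solves \eqref{eqP} up to $O(\delta_0^2)$ in $\mathcal A$.

The operator $f\mapsto f-\mathfrak m_1\,\hat Q*f/(2\pi)$ is a compact perturbation of the identity on $\mathcal A$. It is injective, because $1-\p^2-Q$ has no bounded even null function. By contraction we obtain a solution
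$$\hat P=\lambda^{-1}\hat Q(\cdot/\lambda)+O_{\mathcal A}(\delta_0^2),$$
holomorphic in $\lambda$. The same argument gives uniqueness in a fixed ball of even functions in $L^1(\R)$. So, for real $c$, $q$ is real and independent of $c_0$. The bound for $\hat q$ follows. So does \eqref{estq}, by shifting the contour and using the Cauchy estimate in $\lambda$.

\smallskip\emph{Step 2. Sharp decay.} Now let $|c-c_0|\le c_0^2$, so that $\lambda=1+O(\delta_0^2)$. From here on we write $\delta$ for $\delta_0$. Set
$$p(z)=\sup_{\re\zeta=z}|\hat P-\hat Q|,\qquad p^*(Y)=\sup_{z\ge Y}p(z),$$
and extend $p$ evenly. By Step 1, $p\lesssim\delta^2e^{-3|z|}$. By \eqref{eqP} and \eqref{symb},
\begin{equation}\label{ineqp}
p(z)\le C\delta^2\mathfrak d(z)\langle z\rangle^3e^{-\pi z}+\mu(z)\,\bigl((\bar q+p)*p\bigr)(z),
\end{equation}
where $\bar q(z)=(12|z|+C)e^{-\pi|z|}$ and $\mu(z)=z^{-2}+C\delta^2\mathfrak d(z)$. We claim that, for suitable constants $C_1$ and $B$,
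\begin{equation}\label{claim}
p^*(Y)\le\Gamma(Y)e^{-\pi Y}\quad(0\le Y\le1/\delta),\qquad\Gamma(z)=C_1\delta^2\langle z\rangle^3\mathfrak d(z)e^{B\delta^2z^2}.
\end{equation}
We shall choose, in this order, $\xi_0$ small, $Y_0$, $C_1$, $B$ large, and $\delta$ small. For $Y\le Y_0$ the inequality is strict if $C_1$ is large.

Suppose that \eqref{claim} holds up to some $Y\in[Y_0,1/\delta]$, and let $z=Y+u$ with $u\ge0$. In the convolution we separate the parts where $p$ is evaluated beyond $Y$, at a negative point, or in $[0,Y]$. We use
$$(1+u)^2e^{-\pi u}\le1,\qquad\Gamma(z'+u)\le(1+u)^4e^u\,\Gamma(z')\quad\mbox{for }0\le z'\le1/\delta-u .$$
This gives
\begin{equation}\label{conv}
\bigl((\bar q+p)*p\bigr)(z)\le Cp^*(Y)+C\delta^2ze^{-\pi z}+\frac{e^{-\pi Y}}{1+u}\,(H_1+CH_2),
\end{equation}
where
$$H_1=\int_0^Y\bigl(12(Y-z')+C\bigr)\Gamma(z')\,dz',\qquad H_2=\int_0^Y\Gamma(Y-z')\Gamma(z')\,dz' .$$
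Between $Y$ and $Y+u$, both $\mathfrak d$ and $\mu$ grow at most by the factor $1+u$. So \eqref{ineqp} yields
\begin{equation}\label{boot}
p^*(Y)\le\Bigl(\frac C{C_1}+\frac{\mu(Y)(H_1+CH_2)}{\Gamma(Y)}\Bigr)\Gamma(Y)e^{-\pi Y}+C(Y_0^{-2}+\delta)\,p^*(Y).
\end{equation}
We estimate the middle term, using $\mu(Y)\lesssim Y^{-2}\mathfrak d(Y)$.

\noindent$\bullet$ If $\delta Y\le\xi_0$, then $12\int_0^Y(Y-z')z'^3dz'=\frac35Y^5$ gives
$$\mu H_1/\Gamma\le(1+C\xi_0^2)(\tfrac35+C/Y_0)\le0.7 .$$
$\bullet$ If $\delta Y\ge\xi_0$, then $(Y-z'+1)\mathfrak d(z')\le1/\delta$ gives
$$\mu H_1/\Gamma\lesssim\frac1{\delta Y^2}\int_0^Ye^{-B\delta^2Y(Y-z')}dz'\le\frac1{B\xi_0^3}.$$
$\bullet$ For $z'\le Y/2$ we have $\mathfrak d(z')\le2$ and $\langle z'\rangle\mathfrak d(Y-z')\lesssim Y$. By symmetry,
$$\mu H_2/\Gamma\lesssim C_1\delta^2Y\int_0^{Y/2}e^{-B\delta^2Yz'}dz'\le\frac{C_1}B .$$
With our choices, \eqref{boot} gives $p^*(Y)\le0.9\,\Gamma(Y)e^{-\pi Y}$. So \eqref{claim} follows by continuity.

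Since $\Gamma(Y)/\mu(Y)\lesssim Y^3$, \eqref{conv} now gives $|\hat P*\hat P|\lesssim\delta^{-3}e^{-\pi\min(z,1/\delta)}$. Therefore
\begin{equation}\label{rhat}
\hat r(\delta\zeta)=\frac{c^2}{4\pi\delta}\,\mathfrak b(\delta\zeta)\,(\hat P*\hat P)(\zeta)=O\bigl(e^{-\pi/\delta}e^{-(z-1/\delta)^2/4}\bigr)
\end{equation}
in the strip. This implies \eqref{estr}.

\smallskip\emph{Step 3. The Stokes constant.} Take $c=c_0$, and for $0\le\xi\le1$ set
$$g_\delta(\xi)=\frac\delta{24\pi}\,e^{\pi\xi/\delta}\hat P(\xi/\delta).$$
By \eqref{claim},
\begin{equation}\label{gd}
|g_\delta(\xi)-\xi|\lesssim\delta+\frac{(\xi+\delta)^3}{1-\xi+\delta}.
\end{equation}
Also $|\hat P|\lesssim\delta^{-2}e^{-\pi\xi/\delta}$ beyond $\xi/\delta$. Hence
\begin{equation}\label{PP}
(\hat P*\hat P)(\xi/\delta)=\frac{(24\pi)^2}{\delta^3}\,e^{-\pi\xi/\delta}\Bigl(\int_0^\xi g_\delta(\xi-\xi')g_\delta(\xi')\,d\xi'+O(\delta)\Bigr).
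\end{equation}
By \eqref{eqP}, $g_\delta$ thus solves the equation in \eqref{borel} up to $o(1)$ at each $\xi\in]0,1[$.

Take two sequences $\delta_n,\delta_n'\to0$, and let $e=\limsup|g_{\delta_n}-g_{\delta_n'}|$. By \eqref{gd} and Fatou's lemma, on each compact subinterval of $[0,1[$ we have $e\lesssim\xi^3$ and
$$\xi^2(1-\xi^2)\,e(\xi)\le12(1+C\xi^2)\int_0^\xi(\xi-\xi')\,e(\xi')\,d\xi' .$$
On a short interval $]0,\xi_1]$ this bounds $\sup e/\xi^3$ by $0.7$ times itself. So $e=0$ there, and $e=0$ on $[0,1[$ by Gronwall's lemma. Hence $g_\delta$ converges to a solution $g$ of \eqref{borel}, and the same argument shows that this solution is unique.

The function $g$ is positive on $]0,1[$, because the right-hand side of \eqref{borel} would be positive at a first zero. By \eqref{gd}, the products $g_\delta(\xi)g_\delta(1-\xi)$ are uniformly bounded. So $0<K_*<\infty$, and dominated convergence in \eqref{PP}, together with \eqref{rhat}, gives
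$$\hat r(1)\sim144\pi e^{-\pi/\delta}\int_0^1g(\xi)g(1-\xi)\,d\xi\sim12\pi K_*\tau^{-1/2}.$$
This completes the proof of Proposition \ref{pro1}.

\end{document}
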